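\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Nco}{N_{\rm co}}
\newcommand{\Ntr}{N_{\rm tr}}
\newcommand{\Tpre}{T_{\rm pre}}
\newcommand{\Tpost}{T_{\rm post}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Synthetic Difference in Differences\\ Without a Factor Model}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the average effect on the treated in a panel whose untreated outcomes are an arbitrary function of latent unit factors, latent time factors, and noise. We impose no condition on rank, smoothness, dimension, or factor strength. The identifying assumption is overlap: the latent factors of treated units and periods have bounded densities relative to those of untreated ones. Let $n$ be the smaller of the number of control units and the number of pre-treatment periods. We show that for a large treated block the minimax error is of order $1/\sqrt{n\log n}$, and that a new form of synthetic difference in differences attains it. Because this error is negligible on the root-$n$ scale, one can do uniformly valid inference on the population effect as if the counterfactual outcomes had been observed. The results allow for serial correlation, arbitrary additive trends, and staggered adoption.
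\end{abstract}

\section{Introduction}

Panel methods are used when a policy reaches some units in some periods, and those units and periods differ from the rest in ways that are not observed. The guarantees for these methods come from restrictions on how the unobserved differences enter the outcome. Difference in differences takes them to be additive. Synthetic controls, interactive fixed effects, and matrix completion take them to form a matrix of low rank \citep{adh,bai,mc}. The theory of Synthetic Difference in Differences (SDID) weakens this to approximately low rank \citep{sdid}. Recent nonparametric methods instead use a smooth function of a few latent variables \citep{feng,ai,dhz}.

In this paper we show that none of these restrictions is needed if treated and untreated observations overlap in both dimensions of the panel. We also determine how accurately the treatment effect can then be estimated.

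Consider $N=\Nco+\Ntr$ units and $T=\Tpre+\Tpost$ periods, with the last $\Ntr$ units treated in the last $\Tpost$ periods. We observe $Y_{it}=Y_{it}(1)$ in this block and $Y_{it}=Y_{it}(0)$ elsewhere. The estimand is
\begin{equation}\label{eq:tau}
\tau=\frac{1}{\Ntr\Tpost}\sum_{i>\Nco}\ \sum_{t>\Tpre}\{Y_{it}(1)-Y_{it}(0)\},
\end{equation}
and the untreated outcomes follow
\begin{equation}\label{eq:model}
Y_{it}(0)=A_i+B_t+f(\alpha_i,\beta_t,\varepsilon_{it}).
\end{equation}
The additive effects $A_i,B_t$ are unrestricted. The latent factors $\alpha_i,\beta_t$ may have any dimension, and $f$ is any measurable function with light-tailed values. Treated units draw $\alpha_i$ from different distributions than controls do, and the distribution of $\beta_t$ changes when treatment begins. We require that the corresponding density ratios be bounded.

Write $n=\min(\Nco,\Tpre)$. Our main result is that, when the treated block is large (for example, when $\Ntr$ and $\Tpost$ are proportional to $n$), the minimax error for $\tau$ in this model is of order
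\begin{equation}\label{eq:rate}
\frac{1}{\sqrt{n\log n}}.
\end{equation}
When $\Ntr\Tpost\le n$ it is of order $(\Ntr\Tpost)^{-1/2}$, the same as with no confounding at all.

The logarithm in \eqref{eq:rate} matters for inference. With heterogeneous effects, the sampling error in the average effect over $n$ treated units is of order $n^{-1/2}$. A bias of that order would invalidate the usual confidence intervals. The bias \eqref{eq:rate} is smaller, so unrestricted confounding has no first-order cost. This contrasts with cross-sections, where overlap without smoothness does not give uniform consistency even when the confounders are observed \citep{rr}. The difference is that a panel supplies its own basis functions. Under overlap in time, a unit's average untreated outcome after treatment begins is close to a weighted average of its earlier outcomes, whatever $f$ is.

Like SDID, our estimator is a weighted double difference. What is new is the construction of the weights. We pass once through the control units and pre-treatment periods, and let unit weights and time weights correct each other as fresh observations arrive. Steps of the usual size give the root-$n$ rate. We take steps that are larger by a factor of order $\sqrt{\log n}$, which lowers the bias while making the noise grow exponentially. The main work is to show that a suitable penalty keeps this noise from reaching the estimate.

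\section{The Estimator}\label{sec:est}

We first remove the additive effects. Let $\cI_\star$ and $\cT_\star$ be the first $\lfloor n/2\rfloor$ control units and pre-treatment periods. With bars denoting averages, set
\[
\tilde Y_{it}=Y_{it}-\bar Y_{i,\cT_\star}-\bar Y_{\cI_\star,t}+\bar Y_{\cI_\star,\cT_\star},
\qquad
\tilde Y_{i,\rm post}=\frac1{\Tpost}\sum_{t>\Tpre}\tilde Y_{it}.
\]
Let $\ell=\lceil\log^2n\rceil$ and $J=\lfloor n/(5\ell)\rfloor$. From the remaining controls, form disjoint batches $\cI_0,\dots,\cI_{J-1}$ of $\ell$ units. From the remaining pre-treatment periods, form batches $\cT_0,\dots,\cT_{J-1}$ of $\ell$ consecutive periods, leaving at least $\ell$ unused periods before and after each batch.

The estimator has an exponent $p\ge4$, a constant $\Lambda\ge1$, and a step-size parameter $k\in[1,\log n]$. They determine
\begin{equation}\label{eq:param}
\begin{gathered}
\eta=\sqrt{k/(J\ell)},\qquad h=\ell\eta,\qquad H=Jh,\qquad \gamma=\Lambda\eta,\\
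\nu^2=1+H^2/\Tpost,\qquad \kappa_j=\gamma\,\nu^{2-2p}e^{-\gamma hj}.
\end{gathered}
\end{equation}
Note that $\eta H=k$ and $H^2\asymp nk$. Let $\Pi_j:\mathbb R\to\mathbb R$ be the inverse of the increasing function $x\mapsto x+h\kappa_j|x|^{p-2}x$. It shrinks large values, and does so less as $j$ grows.

\medskip
\noindent\textbf{Algorithm 1 (one-pass SDID).}
\begin{enumerate}
\item Set $\omega_{0,i}=\lambda_{0,t}=0$ for all units $i$ and periods $t$ in the batches.
\item For $j=0,\dots,J-1$, update all of these by
\begin{equation}\label{eq:update}
\begin{aligned}
\lambda_{j+1,t}&=\Pi_j\Big(\lambda_{j,t}+\eta\sum_{i\in\cI_j}\omega_{j,i}\tilde Y_{it}\Big),\\
\omega_{j+1,i}&=\Pi_j\Big(\omega_{j,i}+h\tilde Y_{i,\rm post}-\eta\sum_{t\in\cT_j}(2\lambda_{j+1,t}-\lambda_{j,t})\tilde Y_{it}\Big).
\end{aligned}
\end{equation}
\item For $t\in\cT_j$ set $\hat\lambda_t=\dfrac{2(J-j)}{J(J+1)\ell}\,(2\lambda_{j+1,t}-\lambda_{j,t})$.
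\item Return $\hat\tau_i=\tilde Y_{i,\rm post}-\sum_t\hat\lambda_t\tilde Y_{it}$ for $i>\Nco$, and their average.
\end{enumerate}

\noindent
If $\Tpost\ge\Ntr$, our estimate $\hat\tau$ is this average. Otherwise we run the algorithm with the roles of units and periods exchanged, keeping the same batches. In either case $\hat\tau$ is a weighted double difference of the original outcomes, with weights that may be negative. It takes $O(NT)$ arithmetic operations and evaluations of the $\Pi_j$.

\section{Formal Results}\label{sec:formal}

\subsection{Bias and Noise}

We begin with an informal account of the algorithm. Let $K$ be the integral operator whose kernel is the conditional mean of $\tilde Y_{it}(0)$ given $(\alpha_i,\beta_t)$. Let $b$ be the density of the post-treatment time factors relative to the pre-treatment ones. Time weights proportional to $\lambda(\beta_t)$ leave the imbalance $K(b-\lambda)$, so $b$ plays the role of oracle weights.

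Each batch in \eqref{eq:update} is essentially independent of those used before it. Ignoring the penalty, the expected updates therefore approximate
\[
\dot\lambda=K^*\omega,\qquad \dot\omega=K(b-\lambda)
\]
over a time horizon $H$. This flow is a rotation about $(\omega,\lambda)=(0,b)$. It does not converge, but it keeps $\omega$ bounded. Since $\omega$ is the integral of the imbalance, the average imbalance is $O(1/H)=O(1/\sqrt{nk})$ for every $K$.

Sampling noise multiplies the mean square of the weights by $e^{O(k)}$. With the tapering in step 3, a weight affects the estimate through its product with a residual of size $1/H$, which leaves room to take $k$ of order $\log n$. The difficulty is that large weights and large residuals may fall on the same rare periods. Truncating the weights at a fixed level would interact with the noise and add bias. We instead use a penalty that decays faster than the noise grows, so that the bias it adds is dominated by the energy it removes.

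\subsection{Attainable Accuracy}

Fix a constant $\Gamma\ge4$. All latent variables take values in standard Borel spaces.

\begin{assumption}[Outcomes]\label{a:out}
Model \eqref{eq:model} holds, and $\E\exp\{|f(\alpha,\beta,\varepsilon_{it})|/\Gamma\}\le2$ for every fixed $(\alpha,\beta)$.
\end{assumption}

\begin{assumption}[Sampling]\label{a:samp}
The unit factors $\alpha_1,\dots,\alpha_N$, the process $(\beta_t)$, and the error paths $\varepsilon_{1\cdot},\dots,\varepsilon_{N\cdot}$ are mutually independent. The error paths are identically distributed, and the marginal law of $\varepsilon_{it}$ does not depend on $t$. For $(\beta_t)$ and for each error path, the maximal correlation and absolute regularity coefficients at lag $s$ are at most $\Gamma e^{-s/\Gamma}$.
\end{assumption}

\begin{assumption}[Overlap]\label{a:over}
The factors $\alpha_i$ of the controls have a common law $P$, and the factors $\beta_t$ of the pre-treatment periods have a common marginal law $Q$. The law of each treated $\alpha_i$ has density at most $\Gamma$ relative to $P$. The law of each post-treatment $\beta_t$ has density at most $\Gamma$ relative to $Q$.
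\end{assumption}

\begin{assumption}[Sample Sizes]\label{a:size}
$N+T\le n^{\Gamma}$.
\end{assumption}

Nothing is assumed about $A_i$, $B_t$, or $Y_{it}(1)$. The function $f$, the distributions, and the latent spaces may all change with the sample size, so any number of factors of any strength is allowed. Errors may be heteroskedastic, and may be stationary Gaussian autoregressions.

Assumption~\ref{a:over} is the substantive restriction. It excludes trends other than additive ones. Neither half of it can simply be dropped. For example, suppose that $\beta_t=1\{t>\Tpre\}$, $f=\alpha\beta$ with $\alpha=\pm1$, and $Y_{it}(1)=0$. Then the data say nothing about the treated units' $\alpha_i$, which determine $\tau$.

We measure the treated block by
\[
m_-=\min(n,\Ntr,\Tpost),\qquad m_+=\min\{n,\max(\Ntr,\Tpost)\},\qquad m=m_-m_+.
\]
Thus $m=\Ntr\Tpost$ if neither side of the block exceeds $n$.

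\begin{theorem}\label{thm:upper}
There is $\Lambda_0=\Lambda_0(\Gamma,p)$ such that, for each $\Lambda\ge\Lambda_0$, there is $C=C(\Gamma,p,\Lambda)\ge1$ with the following property. If Assumptions~\ref{a:out}--\ref{a:size} hold, $n\ge C$, and $1\le k\le\log n$, then
\begin{equation}\label{eq:upper}
\E\min(|\hat\tau-\tau|,1)\le\frac{C}{\sqrt{nk}}+Ce^{Ck}\Big[m^{-1/2}+\min\big(n^{-1/2},\,m_+^{-1+1/p}\big)\Big].
\end{equation}
\end{theorem}

\subsection{Limits to Accuracy}

\begin{theorem}\label{thm:lower}
There are universal constants $c,C>0$ such that the following holds for any estimator $\tilde\tau$. Some distribution satisfying Assumptions~\ref{a:out}--\ref{a:over} has
\[
\mathbb P(|\tilde\tau-\tau|\ge c\,r)\ge c,\qquad r=(\Ntr\Tpost)^{-1/2}.
\]
If $m_-\ge C$, the same is true with $r=(n\log n)^{-1/2}$.
\end{theorem}

In the hard case there are about $n\log n$ types of period, each carrying a weak factor, so that most types never occur before treatment. Let $\mathcal R$ denote the minimax value of $\E\min(|\tilde\tau-\tau|,1)$ under Assumptions~\ref{a:out}--\ref{a:over}.

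\begin{corollary}\label{cor:minimax}
Fix $\delta\in(0,1]$. For sample sizes satisfying Assumption~\ref{a:size} and $n$ large,
\[
\mathcal R\asymp
\begin{cases}
(\Ntr\Tpost)^{-1/2}&\text{if }\Ntr\Tpost\le n,\\
(n\log n)^{-1/2}&\text{if }m\ge n^{1+\delta},
\end{cases}
\]
with constants that depend only on $\Gamma$ and $\delta$. Algorithm 1 attains both rates.
\end{corollary}

\begin{proof}
In the first case take $k=1$. In the second, choose $p$ with $(1+\delta)(1-1/p)\ge1+\delta/2$. Since $m_+\ge\sqrt m$, the bracket in \eqref{eq:upper} is at most $2n^{-1/2-\delta/4}$, and we take $k=\delta\log n/(8C)$. Theorem~\ref{thm:lower} gives the lower bounds, since $m_-\ge n^\delta$ in the second case.
\end{proof}

Between these two cases, our bounds agree up to a factor of order $\sqrt{\log n}$ once $m_-$ is large. We do not determine the exact rate there. The tuning constants depend on $\Gamma$, and we have not optimized them or studied performance in small samples.

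\section{Large-Sample Inference}\label{sec:inf}

Let $\tau_i=\Tpost^{-1}\sum_{t>\Tpre}\{Y_{it}(1)-Y_{it}(0)\}$ be the average effect for treated unit $i$. An analyst who observed both potential outcomes would estimate the mean effect in the treated population by $\tau$, and would compute a standard error from the sample variance of the $\tau_i$. We can match this to first order. Let $\hat V$ be the sample variance of the $\hat\tau_i$ returned by Algorithm 1, run without exchanging units and periods.

\begin{theorem}\label{thm:inf}
Consider any sequence of problems satisfying Assumptions~\ref{a:out}--\ref{a:size} with fixed $\Gamma$, and suppose that
\[
m_-\to\infty,\qquad \Ntr=o(n\log m_-).
\]
Take $p=4$, a fixed $\Lambda\ge\Lambda_0$, and $k=c\log m_-$ for a sufficiently small $c=c(\Gamma,\Lambda)>0$. Then
\begin{equation}\label{eq:oracle}
\hat\tau=\tau+o_p(\Ntr^{-1/2}).
\end{equation}
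Suppose also that, given the time factors, the $\tau_i$ are independent and identically distributed with mean $\tau_{\rm pop}$, variance at least $1/\Gamma$, and fourth central moment at most $\Gamma$. Then
\[
\frac{\hat\tau-\tau_{\rm pop}}{(\hat V/\Ntr)^{1/2}}\ \Rightarrow\ \mathcal N(0,1).
\]
\end{theorem}

Because the sequence is arbitrary, the usual normal interval is valid uniformly over the model. The sample size condition holds whenever $\Ntr,\Tpost\to\infty$ and $\Ntr=O(n)$. If $m_-\ge n^\delta$, it reads $\Ntr=o(n\log n)$. By Theorem~\ref{thm:lower}, this condition is then also necessary for any estimator to satisfy \eqref{eq:oracle} uniformly.

The normal limit uses heterogeneity in the effects. Without it, Theorem~\ref{thm:upper} and Markov's inequality still give a conservative interval for $\tau$, whose length has the optimal order in both cases of Corollary~\ref{cor:minimax}.

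\section{Related Work}

Our starting point is \citet{sdid}, from whom we take the weighted double difference and the aim of removing latent factors without estimating them. Their theorem treats the systematic component as a fixed matrix. It requires that this matrix have few large singular values, that the oracle weights satisfy rate conditions, and that $\Nco\gg\Ntr\Tpost\max(\Ntr,\Tpost)\log^2\Nco$. It then gives an efficient normal limit for $\tau$. We sample the latent factors, drop the spectral condition, and allow the treated block to be as large as the control block. Neither result contains the other. \citet{iv} also treat factors and loadings as random confounders, in a linear model with a relatively small treated block. \citet{awz} allow factors of arbitrary strength in panel regression, given a bound on their number.

The closest work on nonparametric panels uses smoothness. \citet{ai} introduce the nonseparable model for this purpose. They prove consistency for a fixed smooth function of finite-dimensional factors, under more general assignment patterns than ours. \citet{ffw} and \citet{aas} use smoothness to obtain a low-rank approximation. \citet{feng} and \citet{dhz} obtain root-$n$ inference by finding units with similar latent factors, under smoothness conditions and with long histories. Unlike us, \citet{dhz} handle a single post-treatment period whose factor need not resemble earlier ones. Our results show that, for an average over periods that overlap with the past, smoothness and dimension restrictions can be removed altogether. They also apply when no two units in the sample are similar.

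With observed covariates, \citet{hmz} study balancing over the unit ball of a reproducing kernel Hilbert space. They show that bounded overlap controls the bias at the root-$n$ scale, and that the bias is negligible for a fixed space under mild conditions. Our problem has a related structure, but the kernel is unobserved and the bound must hold uniformly over kernels.

Logarithmic improvements over plug-in estimators are familiar in functional estimation. Our lower bound adapts the moment-matching argument of \citet{wy}, which \citet{zeng} apply to treatment effects with discrete covariates. Unbiased estimates of products of an unknown operator appear in higher-order influence functions \citep{hoif} and in \citet{kv}, who combine them by polynomial approximation. Without its penalty, our algorithm would be a recursive version of that idea. The update \eqref{eq:update} is a sampled form of the primal--dual iteration of \citet{cp}; see \citet{njls} for stochastic saddle-point methods. To our knowledge, the use of enlarged steps with a decaying penalty, and the resulting rate, are new.

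\appendix

\section{Staggered Adoption}\label{sec:stag}

Suppose that the $\Ntr$ treated units adopt at arbitrary fixed dates after $\Tpre$ and then remain treated. Let $\tau$ be the average effect over all treated cells.

Sort the treated units by adoption date, and halve them repeatedly to form a balanced binary tree. Assign each treated cell $(i,t)$ to the largest node that contains $i$ and has all of its units treated at $t$. The cells assigned to a node form a block: its units times an interval of periods. Estimate the effect in each block as in Section~\ref{sec:est}, always using the $\Nco$ never-treated units and the first $\Tpre$ periods. Let $\hat\tau$ be the average of these estimates, weighted by block size.

\begin{theorem}\label{thm:stag}
Suppose that Assumptions~\ref{a:out}--\ref{a:size} hold, $\max(\Ntr,\Tpost)\le\Gamma n$, $\Ntr\Tpost\ge n^{1+\delta}$, and at least $\Ntr\Tpost/\Gamma$ cells are treated. There are $p,\Lambda,c,C$, depending only on $\Gamma$ and $\delta$, such that $k=c\log n$ and $n\ge C$ give
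\[
\E\min(|\hat\tau-\tau|,1)\le C(n\log n)^{-1/2}.
\]
\end{theorem}

There is no restriction on the number of adoption dates.

\section{Formal Results}

This section states the lemmas behind Theorem~\ref{thm:upper}. They are proved in the next section.

\paragraph{Notation.} The constant $C$ may change from line to line. It depends only on $\Gamma$ and $p$ until $\Lambda_0$ has been chosen in Lemma~\ref{lem:energy}, and may depend on $\Lambda$ afterward. We take $n$ large. Then $H\ge1$, and $h$, $\eta$, and $\gamma$ are smaller than any given constant.

We use three published results.
\begin{enumerate}
\item[(R1)] \citep[Theorem 1.1]{shao} Let $X_1,\dots,X_L$ be centered, with maximal correlation at lag $s$ at most $\Gamma e^{-s/\Gamma}$. For $r\ge2$,
\[
\E\Big|\sum_tX_t\Big|^r\le C_{\Gamma,r}\Big\{L^{r/2}\max_t(\E X_t^2)^{r/2}+L\max_t\E|X_t|^r\Big\}.
\]
\item[(R2)] (Cs\'aki--Fischer; see \citealp[Theorem 5.1]{bradley}) If several processes are independent, the maximal correlation coefficients of the joint process are at most the largest of the individual ones.
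\item[(R3)] \citep[Theorem 21.1]{burk} For martingale differences $X_j$ and $p\ge2$,
\[
\E\Big|\sum_jX_j\Big|^p\le C_p\,\E\Big(\sum_j\E[X_j^2\mid\mathcal F_{j-1}]\Big)^{p/2}+C_p\sum_j\E|X_j|^p.
\]
\end{enumerate}

\subsection{Abstract Setting}\label{sec:abs}

Let $(\cA,P)$ and $(\cB,Q)$ be standard Borel probability spaces, and give their disjoint union the measure $\mu=P+Q$. We write $\|\cdot\|_r$ for the norm of $L^r(\mu)$, and $\|\cdot\|$ for the $L^2$ norm and the associated operator norm. Let $F(x,x')$ be a symmetric function that vanishes on $\cA\times\cA$ and $\cB\times\cB$. In the abstract setting, $\tilde Y_{it}(0)=F(\alpha_i,\beta_t)$ and two conditions hold.

\begin{enumerate}
\item[(A1)] $\sup_x\|F(x,\cdot)\|_p\le C$.
\item[(A2)] The latent factors form $2J+2$ independent groups. These are the batches $\cI_j$, whose members have law $P$; the batches $\cT_j$, whose members have law $Q$; the treated units, in $\cA$; and the post-treatment periods, in $\cB$. Every factor has density at most $\Gamma$ relative to $\mu$. For every group $\mathcal G$, function $\phi$, and $r\in\{2,p\}$,
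\begin{equation}\label{eq:ros}
\E\Big|\sum_{X\in\mathcal G}\{\phi(X)-\E\phi(X)\}\Big|^r\le C\big(|\mathcal G|^{r/2}\|\phi\|^r+|\mathcal G|\,\|\phi\|_r^r\big).
\end{equation}
\end{enumerate}
This setting is symmetric in units and periods.

\subsection{Concrete Setting}

The error $\hat\tau-\tau$ is a function of the centered untreated outcomes $\tilde Y_{it}(0)$ for the units and periods in these groups.

\begin{lemma}\label{lem:reduce}
Under Assumptions~\ref{a:out}--\ref{a:size}, the law of this array is within total variation distance $C/n$ of a mixture of laws that satisfy (A1) and (A2). Moreover, \eqref{eq:ros} holds for every subset of treated units and every interval of post-treatment periods.
\end{lemma}

\subsection{Theorem~\ref{thm:upper} in Condensed Form}

From now on we work in the abstract setting, and run Algorithm 1 without exchanging units and periods. Let $a$ be the average density of the treated units, and let $b$ be that of the post-treatment periods. Both are bounded by $\Gamma$, with $a=0$ on $\cB$ and $b=0$ on $\cA$.

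Let $G$ be the integral operator with kernel $F$. Let $\Sigma$ multiply a function by $-1$ on $\cA$ and by $+1$ on $\cB$. Define
\[
S=\Sigma G=-G\Sigma,\qquad M=I+hG,\qquad \|z\|_M^2=\ip{z}{Mz}.
\]
Then $S$ is skew-adjoint and $S\Sigma=-G$. By (A1) we may assume $\|hG\|\le1/2$. The function $\bar F=\Tpost^{-1}\sum_{t>\Tpre}F(\cdot,\beta_t)$ satisfies $\E\bar F=Gb=-Sb$.

The recursion \eqref{eq:update} defines functions $\omega_j$ on $\cA$ and $\lambda_j$ on $\cB$, with $\omega_{j,i}=\omega_j(\alpha_i)$ and $\lambda_{j,t}=\lambda_j(\beta_t)$. We combine them into functions on the union:
\[
z_j=(\omega_j,\lambda_j),\qquad w_j=(\omega_j,\,2\lambda_{j+1}-\lambda_j)=z_{j+1}+\Sigma(z_{j+1}-z_j).
\]
Define also
\[
e_j=h\kappa_j|z_{j+1}|^{p-2}z_{j+1},\qquad
\xi_j=\eta\sum_{X\in\cI_j}w_j(X)F(\cdot,X)-\eta\sum_{X\in\cT_j}w_j(X)F(\cdot,X)-hSw_j.
\]
Then \eqref{eq:update} says that $z_{j+1}+e_j=z_j+h\bar F+hSw_j+\xi_j$. Equivalently,
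\begin{equation}\label{eq:rec}
M(z_{j+1}-z_j)=hS(z_{j+1}-b)+h(\bar F-\E\bar F)+\xi_j-e_j.
\end{equation}

Reveal the post-treatment periods first, and then $\cI_0,\cT_0,\cI_1,\cT_1,\dots$ in order. The restriction of $w_j$ to $\cA$ is determined before $\cI_j$, and its restriction to $\cB$ before $\cT_j$. So $\xi_j$ is a sum of two martingale differences. Since $|\Pi_j(x)|\le|x|$, (A1) and induction show that
\[
q_j=\E\|w_j\|_p^p\quad\text{and}\quad\E\|z_j\|_p^p
\]
are finite.

We now separate the linear response to the noise from the rest. Put
\[
R=(M-hS)^{-1},\qquad U=RM,\qquad V_s=U^sR,
\]
and
\begin{equation}\label{eq:decomp}
\chi_j=h\sum_{s<j}V_s(\bar F-\E\bar F),\qquad
\zeta_j=\sum_{l<j}V_{j-1-l}\,\xi_l,\qquad
y_j=z_j-b-\chi_j-\zeta_j.
\end{equation}
By \eqref{eq:rec},
\begin{equation}\label{eq:y}
M(y_{j+1}-y_j)=hSy_{j+1}-e_j,\qquad y_0=-b.
\end{equation}

The first lemma describes how a single observation propagates.

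\begin{lemma}\label{lem:prop}
For all $s$ and $j$, $\|V_s\|\le C$ and $\|h\sum_{s<j}V_sG\|\le C$. There are kernels $\Phi_s$ with $\Phi_s(\cdot,x')=V_sF(\cdot,x')$ such that, for almost all $x$ and $x'$,
\[
\|\Phi_s(x,\cdot)\|\le C,\qquad \|\Phi_s(\cdot,x')\|\le C,\qquad \|\Phi_s(\cdot,x')\|_p^p\le C(1+sh)^{p-2}.
\]
\end{lemma}

The second bounds the noise. Its last claim is where the decay of the penalty is used.

\begin{lemma}\label{lem:noise}
For $j\le J$ and almost all $x$,
\begin{gather}
\E\chi_j(x)^2\le C\nu^2,\qquad \E\|\chi_j\|_p^p\le C\nu^{2p-2},\label{eq:chi}\\
\E\zeta_j(x)^2\le C\eta h\sum_{l<j}\E\int\Phi_{j-1-l}(x,x')^2w_l(x')^2\,d\mu(x').\label{eq:zeta2}
\end{gather}
Moreover, with $C$ independent of $\Lambda$,
\begin{equation}\label{eq:zetap}
\sum_{j<J}\kappa_j\E\|\zeta_{j+1}\|_p^p\le C\Lambda^{-p/2}\sum_{j<J}\kappa_jq_j.
\end{equation}
\end{lemma}

The third shows that $y_j$ stays bounded, even though $z_j$ may grow exponentially in $k$.

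\begin{lemma}\label{lem:energy}
Let $\Delta=h\sum_{j<J}\kappa_j\|z_{j+1}\|_p^p$. There is $\Lambda_0(\Gamma,p)$ such that, for $\Lambda\ge\Lambda_0$,
\[
\E\Delta+\E\max_{j\le J}\|y_j\|^2+h\sum_{j<J}\kappa_jq_j\le C.
\]
\end{lemma}

\begin{lemma}\label{lem:second}
If $\Lambda\ge\Lambda_0$ and $v$ is a deterministic function with $0\le v\le1$ and $\int v\,d\mu\le\theta$, then for $j\le J$,
\[
\E\int z_j^2\,v\,d\mu\le Ce^{Ck}(1+\nu^2\theta).
\]
\end{lemma}

Together they give the following result.

\begin{theorem}\label{thm:cond}
In the abstract setting with $\Lambda\ge\Lambda_0$,
\begin{equation}\label{eq:cond}
\E\Big|\frac1{\Ntr}\sum_{i>\Nco}(\hat\tau_i-\tau_i)\Big|\le\frac CH+Ce^{Ck}\Big[\frac{\nu}{H\sqrt{\Ntr}}+\min\Big\{\frac1H,\Big(\frac\nu H\Big)^{2-2/p}\Big\}\Big].
\end{equation}
Also, $\Ntr^{-1}\sum_{i>\Nco}(\hat\tau_i-\tau_i)^2=O_p\{(e^{Ck}\nu^2+\Ntr)/H^2\}$ uniformly over the setting.
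\end{theorem}

To deduce Theorem~\ref{thm:upper}, note that $H^2\asymp nk$ and $(\nu/H)^2\le C/\min(n,\Tpost)$. If $\Tpost\ge\Ntr$, then $\min(n,\Tpost)=m_+$ and $\Ntr\ge m_-$, so \eqref{eq:cond} is bounded by the right side of \eqref{eq:upper}. The other case follows by symmetry. By Lemma~\ref{lem:reduce}, returning to the original model adds at most $C/n$ to the truncated loss.

\section{Proof Details}

\subsection{Proof of Lemma~\ref{lem:reduce}}

We change the distribution in three steps.

\emph{Independent blocks.} The blocks $\cT_\star,\cT_0,\dots,\cT_{J-1}$ and the post-treatment block are at least $\ell$ periods apart. Consider $(\beta_t)$ or one error path. By the definition of absolute regularity and induction, its law on these blocks is within $(J+1)\Gamma e^{-\ell/\Gamma}$ of the product of its laws on the separate blocks. Replace all $N+1$ processes by these product versions. Since $\ell\ge\log^2n$, Assumption~\ref{a:size} shows that this costs at most $1/n$ in total variation.

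\emph{Bounded centering terms.} Write $f_{it}=f(\alpha_i,\beta_t,\varepsilon_{it})$. Then
\[
\tilde Y_{it}(0)=f_{it}-\bar f_{i,\cT_\star}-\bar f_{\cI_\star,t}+\bar f_{\cI_\star,\cT_\star}.
\]
Condition on all unit and time factors. Each $\bar f_{i,\cT_\star}$ and $\bar f_{\cI_\star,t}$ is then an average of $\lfloor n/2\rfloor$ mixing or independent terms. These terms have means at most $\Gamma$ in absolute value and bounded moments of every order. Apply (R1) with $r=2\Gamma+2$, Markov's inequality, and a union bound. With probability at least $1-C(N+T)n^{-\Gamma-1}\ge1-C/n$, all of these averages lie in $[-\Gamma-1,\Gamma+1]$, and hence so does $\bar f_{\cI_\star,\cT_\star}$. Truncate the three centering terms to this interval.

\emph{Absorbing the errors.} Condition on $(\alpha_i)_{i\in\cI_\star}$, $(\beta_t)_{t\in\cT_\star}$, and the errors in $\cI_\star\times\cT_\star$. This produces the mixture in the statement. Let $\epsilon^1,\dots,\epsilon^D$ be independent copies of an error path, and let $\iota_i$ be independent uniform labels in $\{1,\dots,D\}$. For $i\notin\cI_\star$ and $t\notin\cT_\star$, replace $\varepsilon_{it}$ by $\epsilon_t^{\iota_i}$. The law is unchanged when the labels are distinct, so this costs at most $N^2/D$. Now $\tilde Y_{it}(0)$ is a fixed function $F$ of the extended factors
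\[
\alpha_i'=\big(\alpha_i,\iota_i,(\varepsilon_{it})_{t\in\cT_\star}\big),\qquad
\beta_t'=\big(\beta_t,\epsilon_t^1,\dots,\epsilon_t^D,(\varepsilon_{it})_{i\in\cI_\star}\big).
\]
The added coordinates are independent of the original ones, and their laws do not depend on $i$ or $t$. So the density ratios are unchanged, and the groups are independent. By (R2), the maximal correlation bound holds for $(\beta_t')$ within each block, for every $D$. Then (R1) gives \eqref{eq:ros} for all the groups and subgroups in the statement.

It remains to check (A1). Assumption~\ref{a:out} bounds $\|F(\alpha',\cdot)\|_p$ for every $\alpha'$. In the other direction,
\[
\|F(\cdot,\beta')\|_p^p\le C+\frac CD\sum_{u=1}^D\int|f(\alpha,\beta,\epsilon^u)|^p\,dP(\alpha).
\]
Given $\beta$, the summands are independent with bounded second moments. By Chebyshev's inequality, the right side is at most $C$ outside a set of $\beta'$ of probability $C/D$. Set $F=0$ on that set, at a cost of at most $CT/D$. Taking $D$ large completes the proof.\qed

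\subsection{Proof of Lemma~\ref{lem:prop}}

The spectrum of $M$ lies in $[1/2,3/2]$ and $S$ is skew-adjoint, so $R$ exists and $\|R\|\le2$. If $z'=Uz$, then $M(z'-z)=hSz'$. Taking the inner product with $z'$ gives $\|z'\|_M\le\|z\|_M$. Hence $\|U^s\|\le\sqrt3$ and $\|V_s\|\le4$.

From $V_s(M-hS)=U^s$ and $V_sM=U^{s+1}$ we get $hV_sS=U^{s+1}-U^s$. Summing and using $G=-S\Sigma$ gives $h\sum_{s<j}V_sG=(I-U^j)\Sigma$, which is bounded.

Next, $M-hS=I+hG(I+\Sigma)$. We also have $(M-hS)V_0=I$ and $(M-hS)V_s=MV_{s-1}$ for $s\ge1$. Thus
\[
V_0=I-hG(I+\Sigma)V_0,\qquad V_s=V_{s-1}+hGV_{s-1}-hG(I+\Sigma)V_s.
\]
By induction, $V_s=I+GW_s$ with $\|W_s\|\le12h(s+1)$. Define
\[
\Phi_s(x,x')=F(x,x')+\ip{F(x,\cdot)}{W_sF(\cdot,x')}.
\]
Then $\Phi_s(\cdot,x')=V_sF(\cdot,x')$, so its $L^2$ norm is bounded. The difference $\Phi_s(\cdot,x')-F(\cdot,x')$ has bounded $L^2$ norm and supremum at most $C(1+sh)$. Together with (A1), this gives the $L^p$ bound.

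Finally, $G$ commutes with $M$ and anticommutes with $S$. Therefore $RG=GR^*$ and $V_sG=GV_s^*$. So $V_sG$ is self-adjoint, and its kernel $\Phi_s$ is symmetric almost everywhere. This gives the bound on $\|\Phi_s(x,\cdot)\|$.\qed

\subsection{Proof of Lemma~\ref{lem:noise}}

Let $\Psi_j=h\sum_{s<j}\Phi_s$. Then $\chi_j(x)$ is the centered average of $\Psi_j(x,\beta_t)$ over the post-treatment periods. Lemma~\ref{lem:prop} and Minkowski's inequality give
\[
\|\Psi_j(x,\cdot)\|\le CH,\qquad \iint|\Psi_j|^p\,d\mu\,d\mu\le CH^{2p-2}.
\]
By \eqref{eq:ros}, $\E\chi_j(x)^2\le CH^2/\Tpost$ and
\[
\E\|\chi_j\|_p^p\le C(H^2/\Tpost)^{p/2}+C(H^2/\Tpost)^{p-1}.
\]
This proves \eqref{eq:chi}.

Now fix $j$ and $x$. In $\zeta_{j+1}(x)$, step $l\le j$ contributes two martingale differences. Each is $\pm\eta$ times a centered sum of $\Phi_{j-l}(x,X)w_l(X)$ over a batch. Put
\[
v_l(x)=\eta h\int\Phi_{j-l}(x,x')^2w_l(x')^2\,d\mu(x').
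\]
Since $\eta^2\ell=\eta h$, inequality \eqref{eq:ros} bounds their conditional variances by $Cv_l(x)$. This proves \eqref{eq:zeta2}. It also bounds their conditional $p$th moments by
\[
Cv_l(x)^{p/2}+C\eta^{p-1}h\int|\Phi_{j-l}(x,x')w_l(x')|^p\,d\mu(x').
\]
Apply (R3), use $\sum_lv_l^{p/2}\le(\sum_lv_l)^{p/2}$, and integrate over $x$. The kernel $\Phi_s^2$ has bounded row and column integrals, so by Schur's test $\|v_l\|_{p/2}\le C\eta h\|w_l\|_p^2$. Minkowski's inequality in $L^{p/2}(\mathbb P\otimes\mu)$ and the $L^p$ bound of Lemma~\ref{lem:prop} now give
\begin{equation}\label{eq:twoterms}
\E\|\zeta_{j+1}\|_p^p\le C\Big(\eta h\sum_{l\le j}q_l^{2/p}\Big)^{p/2}+C\eta^{p-1}h\sum_{l\le j}\{1+(j-l)h\}^{p-2}q_l.
\end{equation}
Multiply by $\kappa_j=\kappa_le^{-\gamma h(j-l)}$ and sum over $j$. By Young's convolution inequality in $\ell^{p/2}$, the first term contributes at most
\[
C\Big(\eta h\sum_{s\ge0}e^{-2\gamma hs/p}\Big)^{p/2}\sum_l\kappa_lq_l\le C(\eta/\gamma)^{p/2}\sum_l\kappa_lq_l.
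\]
Since $h,\gamma\le1$, the second contributes at most
\[
C\eta^{p-1}\Big(h\sum_{s\ge0}(1+sh)^{p-2}e^{-\gamma hs}\Big)\sum_l\kappa_lq_l\le C(\eta/\gamma)^{p-1}\sum_l\kappa_lq_l.
\]
As $\eta/\gamma=1/\Lambda\le1$ and $p-1\ge p/2$, this proves \eqref{eq:zetap}.\qed

\subsection{Proof of Lemma~\ref{lem:energy}}

Take the inner product of \eqref{eq:y} with $y_{j+1}$. The term involving $S$ vanishes, so
\[
\tfrac12\|y_{j+1}\|_M^2-\tfrac12\|y_j\|_M^2\le-\ip{e_j}{y_{j+1}}
\le\frac{h\kappa_j}{p}\Big(\|b+\chi_{j+1}+\zeta_{j+1}\|_p^p-\|z_{j+1}\|_p^p\Big).
\]
The second inequality is convexity of $|x|^p/p$, whose derivative is $|x|^{p-2}x$. Let
\[
\Delta'=h\sum_{j<J}\kappa_j\|b+\chi_{j+1}+\zeta_{j+1}\|_p^p.
\]
Summing over $j$ gives
\[
\Delta\le C+\Delta',\qquad \max_j\|y_j\|^2\le C+C\Delta'.
\]
We have $|w_j|\le|z_j|+2|z_{j+1}|$ and $z_0=0$, and $\kappa_j$ is decreasing. Hence
\[
h\sum_j\kappa_jq_j\le C\,\E\Delta.
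\]
Also $h\sum_j\kappa_j\le2\nu^{2-2p}$ by \eqref{eq:param}. So \eqref{eq:chi} and \eqref{eq:zetap} give
\[
\E\Delta'\le C+C\Lambda^{-p/2}\,\E\Delta,
\]
with $C$ independent of $\Lambda$. Choose $\Lambda_0$ so that $C\Lambda_0^{-p/2}\le1/2$. Since $\E\Delta$ is finite, it follows that $\E\Delta$ and $\E\Delta'$ are bounded. This proves all three claims.\qed

\subsection{Proof of Lemma~\ref{lem:second}}

Let $\mathcal V$ be the set of functions $v$ in the statement, and let $L_j=\sup_{v\in\mathcal V}\E\int z_j^2v\,d\mu$. We use the decomposition \eqref{eq:decomp}. By Lemma~\ref{lem:energy}, $b+y_j$ contributes at most $C$. By \eqref{eq:chi}, $\chi_j$ contributes at most $C\nu^2\theta$.

For $v\in\mathcal V$, Lemma~\ref{lem:prop} shows that $x'\mapsto\int\Phi_s(x,x')^2v(x)\,d\mu(x)$ is bounded by $C$ and has integral at most $C\theta$. It is therefore $C$ times a member of $\mathcal V$. So \eqref{eq:zeta2} and $|w_l|\le|z_l|+2|z_{l+1}|$ give
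\[
L_j\le C(1+\nu^2\theta)+C\eta h\sum_{l\le j}L_l.
\]
For large $n$ we have $C\eta h\le1/2$, and the term $l=j$ can be moved to the left side. The discrete Gronwall inequality and $\eta hJ=k$ complete the proof.\qed

\subsection{Proof of Theorem~\ref{thm:cond}}

For a treated unit, $\hat\tau_i-\tau_i=u(\alpha_i)$, where $u=\bar F-\sum_t\hat\lambda_tF(\cdot,\beta_t)$. On $\cA$, the second line of \eqref{eq:update} says that
\[
\bar F-\frac1\ell\sum_{X\in\cT_j}w_j(X)F(\cdot,X)=\frac{z_{j+1}-z_j+e_j}{h}.
\]
Average this with the weights $2(J-j)/\{J(J+1)\}$, which sum to one. On $\cA$ we obtain
\begin{equation}\label{eq:u}
u=\frac{2(\bar z+\bar e)}{(J+1)h},\qquad \bar z=\frac1J\sum_{j=1}^Jz_j,\qquad \bar e=\sum_{j<J}\Big(1-\frac jJ\Big)e_j.
\end{equation}
Both $\bar z$ and $\bar e$ are independent of the treated units.

Using $|x|^{p-1}\le1+|x|^p$, Lemma~\ref{lem:energy} gives $\E\|\bar e\|_1\le C+\E\Delta\le C$. Lemma~\ref{lem:second} with $v=1$ gives $\E\|\bar z\|^2\le Ce^{Ck}\nu^2$. By overlap and \eqref{eq:ros},
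\begin{equation}\label{eq:three}
\E\Big|\frac1{\Ntr}\sum_{i>\Nco}u(\alpha_i)\Big|\le\frac CH\Big(1+\frac{e^{Ck}\nu}{\sqrt{\Ntr}}+\E|\ip{a}{\bar z}|\Big).
\end{equation}
The same two bounds, with $\sum_i\bar e(\alpha_i)^2\le(\sum_i|\bar e(\alpha_i)|)^2$, prove the last claim of the theorem.

It remains to bound $\ip{a}{\bar z}$. Since $\ip ab=0$, it equals $\ip a{\bar y}+\ip a{\bar\chi}+\ip a{\bar\zeta}$, where bars denote averages over $j=1,\dots,J$. Lemma~\ref{lem:energy} gives $\E|\ip a{\bar y}|\le C$. For the other two terms, define the deterministic functions
\[
g_l(x)=\ip{a}{\bar V_lF(\cdot,x)},\qquad \bar V_l=\frac1J\sum_{s<J-l}V_s.
\]
Since $g_l=(\bar V_lG)^*a$, Lemma~\ref{lem:prop} gives
\begin{equation}\label{eq:g}
\|g_l\|\le C/H,\qquad \sup_x|g_l(x)|\le C.
\end{equation}
The term $\ip a{\bar\chi}$ is the centered post-treatment average of $h\sum_{l<J}g_l$. This function has bounded $L^2$ norm, so $\E\ip a{\bar\chi}^2\le C$ by \eqref{eq:ros}.

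The term $\ip a{\bar\zeta}=\sum_{l<J}\ip{a}{\bar V_l\xi_l}$ is a martingale. Its differences are $\pm\eta$ times centered batch sums of $w_lg_l$. Hence
\begin{equation}\label{eq:weak}
\E\ip a{\bar\zeta}^2\le\frac{Ck}{J}\sum_{l<J}\E\int w_l^2g_l^2\,d\mu.
\end{equation}
We bound this in two ways. First, by \eqref{eq:g}, Lemma~\ref{lem:second} applies with $v=g_l^2/C$ and $\theta=H^{-2}$. As $\nu^2\le2H^2$, the right side of \eqref{eq:weak} is at most $Ce^{Ck}$.

Second, H\"older's inequality and \eqref{eq:g} give
\[
\E\int w_l^2g_l^2\,d\mu\le q_l^{2/p}\,\|g_l^2\|_{p/(p-2)}\le Cq_l^{2/p}H^{-2+4/p}.
\]
We have $\kappa_l\ge\gamma\nu^{2-2p}e^{-\Lambda k}$ and $\gamma H=\Lambda k\ge1$. So Lemma~\ref{lem:energy} gives $J^{-1}\sum_lq_l\le Ce^{\Lambda k}\nu^{2p-2}$. By Jensen's inequality, the right side of \eqref{eq:weak} is at most $Ce^{Ck}\nu^{4-4/p}H^{-2+4/p}$.

Substituting the smaller of the two bounds into \eqref{eq:three} gives \eqref{eq:cond}.\qed

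\section{Proof of Theorem~\ref{thm:lower}}

Set $A_i=B_t=Y_{it}(1)=0$. Then $\tau=-\bar Y(0)$, where $\bar Y(0)$ is the average of $Y_{it}(0)$ over the treated block.

\paragraph{The first bound.} Let the $Y_{it}(0)$ be independent random signs. Then $\tau$ is symmetric and independent of the data. By the Paley--Zygmund inequality, $|\tau|\ge(\Ntr\Tpost)^{-1/2}/2$ with probability at least $3/16$. By symmetry, any estimator has an error at least this large with probability at least $3/32$.

\paragraph{A family of panels.} For the second bound we use independent factors and no errors. By symmetry we may assume that $n=\Tpre$. Let $L=\lceil2\log n\rceil$, and let $d$ be the smallest odd integer with $d\ge68e^2nL$. If $\Ntr\Tpost\le Cd$, the first bound suffices, so we assume that $\Ntr\Tpost>Cd$ for a large constant $C$.

Take $\alpha\in\{-1,1\}^d$, $\beta\in\{1,\dots,d\}$, and $f(\alpha,\beta)=\alpha(\beta)$, the $\beta$th coordinate of $\alpha$. The parameters are signs $s_1,\dots,s_d$ and numbers $x_1,\dots,x_d\ge1$, with averages $\bar s$ and $\bar x$. The distributions are as follows.
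\begin{itemize}
\item Controls have uniform $\alpha$. Treated units have density $1+\operatorname{sign}\{\sum_js_j\alpha(j)\}$ relative to the uniform law.
\item Before treatment, $\beta=j$ with probability $x_j/(d\bar x)$. Afterward, $\beta$ is uniform.
\end{itemize}
Assumptions~\ref{a:out}--\ref{a:over} hold whenever $\bar x\le4$.

For a treated unit, $\E\alpha(j)=s_jr_d$, where $dr_d$ is the mean absolute value of a sum of $d$ random signs. Thus $(3d)^{-1/2}\le r_d\le d^{-1/2}$. The Hoeffding decomposition gives
\begin{equation}\label{eq:var}
\E\bar Y(0)=r_d\bar s,\qquad \operatorname{Var}\bar Y(0)\le\frac{2}{d\Ntr}+\frac1{d\Tpost}+\frac1{\Ntr\Tpost}.
\end{equation}
For $C$ large and $m_-\ge C$, it follows that $|\bar Y(0)-r_d\bar s|\le r_d/32$ with probability at least $7/8$.

For treated units, the law of $(s_j\alpha(j))_{j\le d}$ does not depend on the parameters. We observe only those coordinates of their $\alpha$ that are selected before treatment. Hence the entire data set can be generated from $(\beta_t,s_{\beta_t})_{t\le n}$ using randomness that does not depend on the parameters.

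\paragraph{Two priors.} No polynomial $\pi$ of degree less than $L$ is uniformly within distance less than $1/8$ of $1/x$ on $[1,1+16L^2]$. Such a polynomial would have $|\pi|\le2$ there, and hence $|\pi'|\le1/4$ by Markov's polynomial inequality. But it would also have $\pi(1)-\pi(2)>1/4$. By the Hahn--Banach and Riesz theorems, there is a signed measure $\sigma$ on this interval with total variation one and
\[
\int x^l\,d\sigma=0\quad(0\le l<L),\qquad \int x^{-1}d\sigma\ge1/8.
\]

Define two laws $\mathbb P_\pm$ for a pair $(x,s)$. On the first part of the probability space, $x$ has the measure $x^{-1}d|\sigma|(x)$ and $s=\pm(d\sigma/d|\sigma|)(x)$. On the remaining mass, $x=1$ and $s$ is a fair sign. The two laws differ only by reversing $s$, and
\begin{equation}\label{eq:prior}
\E_\pm x\le2,\qquad \pm\E_\pm s\ge1/8,\qquad \E_\pm[sx^l]=0\quad(1\le l\le L).
\end{equation}
Draw the $d$ pairs $(x_j,s_j)$ independently from $\mathbb P_+$ or from $\mathbb P_-$. Since $\E x^2\le34L^2$ and $L^2/d\to0$, we have $\bar x\le4$ and $\pm\bar s\ge3/32$ with probability tending to one. By \eqref{eq:var}, $\pm\bar Y(0)\ge r_d/16$ with probability at least $7/8-o(1)$.

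\paragraph{The priors cannot be distinguished.} Let $\varrho=2n/d$, and let the $X_j$ be conditionally independent Poisson variables with means $\varrho x_j$. Their sum is at least $n$ except with probability at most $2/n$. On that event, list each $j$ exactly $X_j$ times, put the list in random order, and keep the first $n$ entries. This gives a sample with the law of $(\beta_t)_{t\le n}$. So it suffices to compare the two laws of $(X_j,\,s_j1\{X_j>0\})_{j\le d}$, which have independent coordinates.

For one coordinate, the total variation distance is
\[
\sum_{l\ge1}\Big|\E_+\Big[s\,e^{-\varrho x}\frac{(\varrho x)^l}{l!}\Big]\Big|
\le\sum_{v\ge1}\frac{(2\varrho)^v}{v!}\,\big|\E_+[sx^v]\big|
\le\sum_{v>L}\frac{(34\varrho L^2)^v}{v!}\le e^{-L}.
\]
Here we expanded the exponential, and then used \eqref{eq:prior}, $x\le17L^2$, and $34\varrho L^2\le L/e^2$. The two laws of the data are therefore within $de^{-L}+4/n=o(1)$ in total variation.

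Under one of the priors, then, $\tilde\tau$ fails to have the sign $\mp$ with probability at least $1/2-o(1)$. Under that prior, $|\tilde\tau-\tau|\ge r_d/16$ and $\bar x\le4$ hold together with probability at least $3/8-o(1)$. So for large $n$, some parameter value satisfying the assumptions has $|\tilde\tau-\tau|\ge r_d/16$ with probability at least $1/4$. Since $d\asymp n\log n$, this proves the theorem.\qed

\section{Proofs of Theorems~\ref{thm:inf} and~\ref{thm:stag}}

\subsection{Proof of Theorem~\ref{thm:inf}}

Choose $c$ so that $e^{Ck}\le m_-^{1/8}$ for the constants in Theorems~\ref{thm:upper} and~\ref{thm:cond}. Since $\Ntr=o(nk)$, eventually $\min(\Ntr,n)\ge\Ntr/k$. Hence $m\ge m_-\Ntr/k$ and $m_+\ge\Ntr/k$. Theorem~\ref{thm:upper} with $p=4$ gives
\[
\sqrt{\Ntr}\;\E\min(|\hat\tau-\tau|,1)\le C\sqrt{\frac{\Ntr}{nk}}+Cm_-^{1/8}\sqrt k\,\big(m_-^{-1/2}+m_-^{-1/4}\big)\to0.
\]
This proves \eqref{eq:oracle}. By Theorem~\ref{thm:cond} and Lemma~\ref{lem:reduce},
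\[
\frac1{\Ntr}\sum_{i>\Nco}(\hat\tau_i-\tau_i)^2=O_p\Big(\frac{e^{Ck}}{m_-}+\frac{\Ntr}{nk}\Big)=o_p(1).
\]
So $\hat V^{1/2}$ differs from the sample standard deviation of the $\tau_i$ by $o_p(1)$. The moment conditions give Lyapunov's central limit theorem for $\tau-\tau_{\rm pop}$ and consistency of that standard deviation, conditionally on the time factors. Slutsky's lemma completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:stag}}

Apply Lemma~\ref{lem:reduce} once to the whole panel, and work in the abstract setting. Let $\vartheta=(1+1/p)/2$. Consider a block with $s$ cells. Neither of its sides exceeds $\Gamma n$, so Theorem~\ref{thm:cond} bounds the mean absolute error of its estimate by
\[
C(nk)^{-1/2}+Ce^{Ck}s^{\vartheta-1}.
\]
At depth $l$ the tree has at most $2^l$ nodes, each with at most $2^{1-l}\Ntr$ units. In any period the treated units form an initial segment of the sorted list, so at most one node at each depth receives cells from that period. The blocks at depth $l$ therefore contain at most $2^{1-l}\Ntr\Tpost$ cells in total. By concavity, their sizes satisfy
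\[
\sum s^{\vartheta}\le2^{l(1-\vartheta)}\big(2^{1-l}\Ntr\Tpost\big)^{\vartheta}\le2\cdot2^{-l/p}(\Ntr\Tpost)^\vartheta.
\]
Sum over $l$ and divide by the number of treated cells. This gives
\[
\E|\hat\tau-\tau|\le C(nk)^{-1/2}+Ce^{Ck}(\Ntr\Tpost)^{-(1-1/p)/2}.
\]
Choose $p$ and $k$ as in the proof of Corollary~\ref{cor:minimax}. Returning to the original model adds at most $C/n$ to the truncated loss.\qed

\end{document}
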